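\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.9cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Tw}{\operatorname{Tw}}
\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\Loc}{\operatorname{Loc}}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\cone}{\operatorname{cone}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\ov}{\overline}

\title{Wrapped Fukaya categories of intermediate growth}
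\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For each $m\geq 2$ we construct Weinstein manifolds whose entire wrapped Fukaya category grows like $\exp(p^{1/m})$ in the action $p$. Thus Milnor's alternative between polynomial and exponential growth fails for these categories, and so does the analogue of Grigorchuk's gap conjecture.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Three questions}
Let $X$ be a Weinstein manifold of finite type. For Lagrangians $K,L$ in its wrapped Fukaya category $\W(X)$, let $\gamma_{K,L}(p)$ be the dimension of the part of $HW^\bullet(K,L)$ of action at most $p$. Up to rescaling, these functions are invariants. If $K=L$ is a cotangent fiber over a closed aspherical manifold, one recovers the growth function of the fundamental group.

In general, $\W(X)$ has the finiteness properties of such a group: it is built from finitely many cells, and it is Calabi--Yau \cite{ganatra}. The classical problems on the growth of groups therefore have natural counterparts.

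\begin{enumerate}
\item\label{q:milnor} (Milnor's problem.) If none of the functions $\gamma_{K,L}$ grows exponentially, are they all bounded by polynomials?
\item\label{q:gap} (Grigorchuk's gap.) Is this at least true if they all grow more slowly than $\exp(p^\alpha)$, for $\alpha=1/2$ or for some other universal $\alpha>0$?
\item\label{q:algebra} Leaving geometry aside, can the total cohomology of a Calabi--Yau dg algebra with finitely many cells have intermediate growth?
\end{enumerate}

\subsection{Earlier work}
Growth rates were introduced into this subject by Seidel \cite{seidel} and McLean \cite{mclean}. Regarding \eqref{q:milnor}, the growth is always at most exponential, by C\^ot\'e--Kartal \cite{ck}. It is at most polynomial for affine varieties and for fillings of links of singularities \cite{mclean}. It is exponential in the examples of Alves--Meiwes \cite{am} and C\^ot\'e \cite{cote}. For cotangent bundles of simply connected spin manifolds, the answer to \eqref{q:milnor} in characteristic zero is yes, by the elliptic--hyperbolic dichotomy \cite{fht} and Gromov's linear bound on lengths of cycles in the loop space \cite{gromov}. We have not found a Weinstein manifold in the literature whose wrapped Fukaya category lies between the two regimes.

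Regarding \eqref{q:gap}, Grigorchuk \cite{grigorchuk} constructed finitely generated groups of intermediate growth. His gap conjecture says that growth slower than $\exp(\sqrt p)$ is polynomial; see \cite{gap}. As far as we know, both this conjecture and Milnor's problem for finitely presented groups are open. So fundamental groups are not available as a source of examples.

Regarding \eqref{q:algebra}, there are finitely presented algebras of intermediate growth; see \cite{kocak} and its references. They give dg algebras with finitely many cells whose $H^0$ has intermediate growth, but they give no such bound on the rest of the cohomology.

\subsection{The results of this note}
Write $f\preceq g$ if $f(p)\leq Cg(Cp+C)+C$ for some $C$, and $f\asymp g$ if $f\preceq g\preceq f$. The following theorem answers \eqref{q:milnor} and \eqref{q:gap} negatively.

\begin{theorem}\label{thm:main}
Let $m\geq2$ be an integer. For all sufficiently large $n$ there are a $2$-connected Weinstein manifold $X$ of finite type and dimension $2n$, and a Lagrangian disk $\Delta$ generating $\W(X;\C)$, such that:
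\begin{itemize}
\item[(a)] $\gamma_{K,L}\preceq\exp(p^{1/m})$ for all $K,L\in\W(X;\C)$;
\item[(b)] $\gamma_{\Delta,\Delta}\asymp\exp(p^{1/m})$.
\end{itemize}
\end{theorem}

The main difficulty is (a), which says that there is no exponential growth anywhere in the category. The theorem rests on a positive answer to \eqref{q:algebra}; the terms are defined in Section~\ref{ss:word}.

\begin{theorem}\label{thm:algebra}
For each $m\geq2$ there is a finite cell Calabi--Yau dg algebra over $\C$ with word growth $\asymp\exp(p^{1/m})$.
\end{theorem}

The algebra is obtained from a Weyl algebra by killing three families of modules. The extensions between members of these families are directed, and they are arranged in infinite chains. Each step along a chain multiplies the size of the bar complex by a constant, but the $l$-th step costs about $l^{m-1}$ letters. So words of length $p$ can make only about $p^{1/m}$ steps.

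Section~\ref{s:def} compares word growth with action growth. Section~\ref{s:op} realizes localizations by Weinstein manifolds, and Section~\ref{s:alg} constructs the algebra. The proofs use characteristic zero and high dimension. They make no assertion about symplectic cohomology or about the topological entropy of Reeb flows.

\subsection{Context and credits}
Alves and Meiwes \cite{am} bounded action growth from below by the word growth of $HW^\bullet$. C\^ot\'e \cite{cote} combined this with the gluing results of \cite{gps2} in order to carry such bounds across handle attachments. Proposition~\ref{prop:compare} is a chain level form of their argument, which gives upper bounds as well. Its Floer theoretic input is \cite{ck}. Localizing a Fukaya category by removing Lagrangian disks is a technique of Lazarev--Sylvan \cite{ls}, preceded by Abouzaid--Seidel \cite{as}. Makar-Limanov \cite{ml} showed that inverting finitely many elements of a Weyl algebra can produce exponential growth.

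\section{Definitions and general facts}\label{s:def}

\subsection{Action growth}
Fukaya categories are $\Z$-graded with coefficients in $\C$. Our Weinstein manifolds are $2$-connected, so grading and orientation data exist and are unique. Passing to opposite categories has no effect on growth, and we suppress it from the notation. ``Generates'' means by shifts and cones.

Let $H$ be a Hamiltonian which is cylindrical with positive slope at infinity. Following \cite{mclean,ck}, set
\[
\gamma_{K,L}(p)=\rank\big(HF^\bullet(\phi_{pH}K,L)\to HW^\bullet(K,L)\big).
\]
Up to $\asymp$, this does not depend on $H$.

\subsection{Filtered complexes}
Filtrations are increasing, exhaustive and bounded below, and each $F^p$ is finite dimensional. A \emph{filtered quasi-isomorphism} is a quasi-isomorphism on every $F^p$. For a filtered complex $V$, put
\[
r_V(p,q)=\rank\big(H(F^pV)\to H(F^qV)\big),\qquad \gamma_V(p)=r_V(p,\infty)=\dim F^pH(V).
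\]

\begin{definition}
The complex $V$ has \emph{depth} at most $c$ if every boundary lying in $F^pV$ has a primitive in $F^{p+c}V$. For $\alpha>0$, it is \emph{$\alpha$-small} if there is a $C$ with $r_V(p,Cp)\leq\exp(Cp^\alpha)$ for all $p\geq1$.
\end{definition}

\begin{lemma}\label{lem:filt}
Let $0\to V'\to V\to V''\to0$ be exact on every $F^p$.
\begin{itemize}
\item[(a)] For $p\leq q\leq s$ we have $r_V(p,s)\leq r_{V''}(p,q)+r_{V'}(q,s)$. In particular, an extension of $\alpha$-small complexes is $\alpha$-small.
\item[(b)] Suppose that $H(V')\to H(V)$ is injective and that $V',V''$ have depths at most $c',c''$. Then $V$ has depth at most $c'+c''$, and every class in $F^pH(V'')$ lifts to $F^{p+c'}H(V)$.
\item[(c)] A tensor product of any number of complexes of depth at most $c$ has depth at most $c$. The K\"unneth isomorphism identifies the filtrations.
\end{itemize}
\end{lemma}

\begin{proof}
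(a) The classes in $H(F^pV)$ which vanish in $H(F^qV'')$ form a subspace of codimension at most $r_{V''}(p,q)$. Their images in $H(F^qV)$ come from $H(F^qV')$.

(b) Let $v\in F^pV$ be a boundary. Subtracting the differential of an element of $F^{p+c''}V$, we move it into $F^{p+c''}V'$, where it is a boundary by injectivity. This bounds the depth. Next, lift a cycle of $F^pV''$ to $v\in F^pV$. Then $dv$ is a boundary in $V'$, so $dv=dv'$ with $v'\in F^{p+c'}V'$. The cycle $v-v'$ is the required lift.

(c) A filtered complex is a direct sum of one-dimensional complexes and of two-dimensional acyclic ones (its barcode). The claim is immediate for products of these.
\end{proof}

\subsection{Word growth}\label{ss:word}
A \emph{finite cell algebra} is a dg algebra which is free on finitely many ordered generators, the differential of each involving only earlier ones. Give the generators positive weights such that $d$ does not increase weight, and filter by weight. The resulting function $\gamma$ is the \emph{word growth}.

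A filtered dg algebra is \emph{cellular} if it receives a filtered quasi-isomorphism of dg algebras from a weighted finite cell algebra. We will use the following observation repeatedly: a homomorphism from a weighted finite cell algebra to a filtered algebra sends $F^p$ into $F^{Cp}$ for some $C$. Since finite cell algebras are cofibrant, their word growth is thus a quasi-isomorphism invariant up to $\asymp$.

\subsection{Facts about wrapped Fukaya categories}

\begin{fact}[{\cite[Thms.\ 1.20, 1.28 and Cor.\ 1.29]{gps2}}]\label{fact:gps2}
The following hold after passing to twisted complexes.
\begin{itemize}
\item[(a)] Removing a mostly Legendrian stop induces the quotient by its linking disks.
\item[(b)] Gluing two Weinstein sectors along a Weinstein hypersurface induces a homotopy pushout of wrapped Fukaya categories.
\item[(c)] Attaching a subcritical handle away from the stop does not change the category.
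\end{itemize}
\end{fact}

The equivalence in (c) is a zigzag of functors induced by inclusions. Hence it is compatible with the inclusion of a collar of the stop.

\begin{fact}[{\cite[Thm.\ 1.1 and Prop.\ 1.3]{gps3}}]\label{fact:gps3}
Let $Q$ be an analytic manifold and $\Lambda\subset S^*Q$ a closed subanalytic Legendrian. Then $\Perf\W(T^*Q,\Lambda)$ is equivalent to $\Sh_\Lambda(Q)^c$, the compact objects among sheaves microsupported in $\Lambda$ at infinity. Cotangent fibers corepresent stalks, and linking disks corepresent microstalks. An open inclusion induces the left adjoint of restriction.
\end{fact}

For $\Lambda=\emptyset$ and $Q$ connected, this category is $\Loc(Q)^c=\Perf C_\bullet(\Omega Q)$. A fiber corresponds to the free module, and it generates $\W(T^*Q)$.

By Giroux--Pardon \cite{gp}, a Weinstein manifold $X$ admits a Lefschetz fibration after deformation. Let $\mathfrak f$ be the core of a fiber at infinity. The thimbles form an exceptional collection which generates $\W(X,\mathfrak f)$ \cite[Cor.\ 1.17]{gps2}. Let $\mathcal D$ be the finite set of linking disks of $\mathfrak f$.

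\begin{fact}[{\cite[Thm.\ 7.2]{ck}}]\label{fact:ck}
Filter the morphism complexes of the quotient $\W(X,\mathfrak f)/\mathcal D$ by bar length. The growth function of the complex from $K$ to $L$ is then $\asymp\gamma_{K,L}$.
\end{fact}

\subsection{From words to action}

\begin{proposition}\label{prop:compare}
Suppose that a Lagrangian $\Delta$ generates $\W(X)$. Let $R$ be a filtered dg algebra which is quasi-isomorphic to $CW^\bullet(\Delta,\Delta)$ after forgetting the filtration.
\begin{itemize}
\item[(a)] If $R$ is $\alpha$-small, then $\gamma_{K,L}\preceq\exp(p^\alpha)$ for all $K,L$.
\item[(b)] If $T$ is cellular and some homomorphism $T\to R$ is injective on cohomology, then $\gamma_T\preceq\gamma_{\Delta,\Delta}$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\mathcal B_0$ be the cobar--bar resolution of a minimal model for the category of thimbles. That category is directed, so $\mathcal B_0$ is a semi-free dg category with finite dimensional morphism complexes. Perturb $K,L,\Delta$ off $\mathfrak f$. Represent them, and the objects of $\mathcal D$, in $\Tw\mathcal B_0$, and let $\mathcal B$ be the full subcategory on these finitely many objects.

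Let $\mathcal C$ be the Drinfeld quotient \cite{drinfeld}, obtained from $\mathcal B$ by adjoining an element $\epsilon_D$ with $d\epsilon_D=\mathrm{id}_D$ for each $D\in\mathcal D$. Filter it by the number of $\epsilon$'s. This is the bar length filtration, which quasi-equivalences preserve up to filtered quasi-isomorphism. So Fact~\ref{fact:ck} gives $\gamma_{K,L}\asymp\gamma_{\mathcal C(K,L)}$.

(a) As $\mathcal B_0$ is cofibrant, stop removal is represented by a dg functor $\mathcal B_0\to\Tw R$. It extends to $\mathcal B$ and sends $\mathcal D$ to contractible objects. Choosing contractions, we obtain a dg functor $\Psi:\mathcal C\to\Tw R$. It is fully faithful on cohomology by Fact~\ref{fact:gps2}(a).

The complex $V=\hom(\Psi K,\Psi L)$ consists of matrices over $R$. After suitably shifting the filtrations on the entries, it is a finite iterated extension of shifts of $R$. So it is $\alpha$-small by Lemma~\ref{lem:filt}(a). The space $F^p\mathcal C(K,L)$ is spanned by products of at most $2p+1$ elements of a fixed finite set. Hence $\Psi$ maps it into $F^{Cp+C}V$, and $\gamma_{\mathcal C(K,L)}\preceq\gamma_V\preceq\exp(p^\alpha)$.

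(b) Let $\hat T\to T$ be a finite cell model. By cofibrancy, $\hat T\to R\simeq\mathcal C(\Delta,\Delta)$ is represented by a homomorphism. This is injective on cohomology and sends $F^p$ into $F^{Cp}$.
\end{proof}

\section{Operations which localize the wrapped Fukaya category}\label{s:op}

In this section, quotients of categories of perfect modules are idempotent completed.

\subsection{Killing a local system}

\begin{proposition}\label{prop:carve}
Let $Q$ be a closed $2$-connected $n$-manifold. Let $\nu\subset Q$ be a smooth regular neighborhood of a $2$-connected complex of dimension at most $n-4$, and suppose that $\nu$ embeds in $\R^n$. Let $G$ be the $C_\bullet(\Omega Q)$-module of chains on the homotopy fiber of $\nu\to Q$. Then there is a $2$-connected Weinstein manifold $X$ of dimension $2n$ with
\[
\Perf\W(X)\simeq\Perf C_\bullet(\Omega Q)/\langle G\rangle .
\]
The free module corresponds to a Lagrangian disk $\Delta$ which generates $\W(X)$.
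\end{proposition}

\begin{proof}
\emph{Step 1: subcritical handles.} Let $S$ be the sector $T^*(Q\setminus\operatorname{int}\nu)$, and let $\Delta$ be one of its fibers. Let $X_\nu$ be the convex completion of the sector $T^*\nu$, and let $\Lambda_0\cong\partial\nu$ be the boundary of its zero section. Then $T^*Q=(X_\nu,\Lambda_0)\cup S$, glued along $T^*\partial\nu$.

Embed $\nu$, with analytic boundary, in the interior of a ball $\mathbb D\subset\R^n$. The convex completion of $T^*\mathbb D$ is $\C^n$. The cobordism $\mathbb D\setminus\operatorname{int}\nu$ is connected and has nonempty outgoing boundary, so it has a handle decomposition without $n$-handles. Hence $\C^n$ is obtained from $X_\nu$ by attaching subcritical handles along the zero section.

Let $\Lambda\subset S^*\mathbb D\subset\partial_\infty\C^n$ be the microsupport at infinity of the constant sheaf on the closed set $\nu$. It is one of the two conormal lifts of $\partial\nu$. Viewed in $\partial_\infty X_\nu$, it is a Reeb push-off of $\Lambda_0$, and it avoids the handles. Fact~\ref{fact:gps2}(c) gives
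\begin{equation}\label{eq:sub}
\Tw\W(\C^n,\Lambda)\simeq\Tw\W(X_\nu,\Lambda_0)=\Tw\W(T^*\nu),
\end{equation}
compatibly with the functors from $\W(T^*\partial\nu)$. In particular, the linking disk $D_\Lambda$ corresponds to a fiber of $T^*\nu$. Put $X'=(\C^n,\Lambda)\cup S$. By Fact~\ref{fact:gps2}(b), \eqref{eq:sub} extends to an equivalence $\Tw\W(X')\simeq\Tw\W(T^*Q)$ which fixes $\Delta$.

\emph{Step 2: the disk $L=\R^n\subset\C^n$ represents $G$, up to shift.} The category $\W(T^*\mathbb D,\Lambda)$ is $\W(\C^n,\Lambda\sqcup\partial_\infty L)$. Let $L^-$ be a small negative push-off of $L$. Wrapping it back towards the stop $\partial_\infty L$ is cofinal, since its boundary leaves every compact subset of the complement of the stop. During this wrapping it meets a given fiber once and misses $D_\Lambda$. By Fact~\ref{fact:gps3}, it corresponds to a sheaf with one-dimensional stalks and zero microstalks. Up to shift, this is the constant sheaf, which corepresents global sections.

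Now remove the stop $\partial_\infty L$. Its linking disk is a fiber over a point outside $\nu$. So $\Perf\W(\C^n,\Lambda)$ consists of the compact objects among those sheaves in $\Sh_\Lambda(\operatorname{int}\mathbb D)$ which vanish outside $\nu$. These sheaves are the pushforwards of local systems on $\nu$, and their microstalk is their stalk on $\nu$. The object $L$ still corepresents global sections, so it is the constant local system. Thus $\hom(D_\Lambda,L)$, taken in the sheaf convention, has one-dimensional cohomology.

It follows that \eqref{eq:sub} takes $L$ to an object of $\Loc(\nu)$ with one-dimensional stalk. This object is constant up to shift, because $\nu$ is simply connected. By Fact~\ref{fact:gps3}, its image in $\Loc(Q)$ is $C_\bullet(\Omega Q)\otimes^{\mathbb L}_{C_\bullet(\Omega\nu)}\C=G$.

\emph{Step 3: removing $L$.} Present $\C^n$ by a cancelling pair of handles of indices $n-1$ and $n$. Then $\C^n=X_0\cup h$, where $X_0=T^*S^{n-1}\times\C$ and $h$ is a critical handle with cocore $L$. Since $\Lambda$ misses $\partial_\infty L$, we may take $h$ so thin that $\Lambda\subset\partial_\infty X_0$. Set $X=(X_0,\Lambda)\cup S$, so that $X'=X\cup h$.

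Let $\sigma$ be the attaching sphere of $h$. By Fact~\ref{fact:gps2}(b), $\W(X')$ is the pushout of
\[
\W(X,\sigma)\leftarrow\W(T^*\sigma)\to\W(T^*D^n).
\]
Killing the generator $L$ of the last term leaves the quotient of $\W(X,\sigma)$ by its linking disk. By Fact~\ref{fact:gps2}(a), this is $\W(X)$. So $\Tw\W(X)\simeq\Tw\W(X')/L$, with $\Delta$ going to $\Delta$. Finally, $X'\simeq Q/\nu$ is $2$-connected, and it is obtained from $X$ by attaching an $n$-cell. So $X$ is $2$-connected.
\end{proof}

\subsection{Killing a twisted complex}

\begin{proposition}\label{prop:realize}
Let $M$ be a closed, $2$-connected, stably parallelizable manifold, and let $U=C_\bullet(\Omega M;\Q)$. Let $G\in\Tw U$ be such that the trivial module $\Q$ lies in the thick subcategory generated by $G$. For all large $N$, there is a $2$-connected Weinstein manifold $X$ of dimension $2(\dim M+N)$ with
\[
\Perf\W(X)\simeq\Perf(U\otimes\C[y])/\langle G\otimes\C[y]\rangle,
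\]
where $y$ has homological degree $N-1$. The free module corresponds to a generating Lagrangian disk.
\end{proposition}

\begin{proof}
Shift $G$ so that its cells lie in homological degrees $[a,2a-2]$ with $a\geq4$. We construct a finite complex $\Gamma\supset M$ and a retraction $\Gamma\to M$ whose homotopy fiber $\tilde\Gamma$ has reduced rational chains $G$, as a $U$-module.

Start with $\Gamma=M$, and add the cells of $G$ one at a time. At each stage $\tilde\Gamma$ is $(a-1)$-connected, and the next cell is attached along a reduced homology class of degree less than $2a-2$. By the rational Hurewicz theorem, a nonzero multiple of this class is represented by a sphere in $\tilde\Gamma$. That is a sphere in $\Gamma$ together with a nullhomotopy of its image in $M$. Attach a cell along it and extend the retraction. This attaches a free $\Omega M$-cell to $\tilde\Gamma$, so on chains it forms the required cone. At the end, $C_\bullet(\tilde\Gamma;\Q)\simeq\Q\oplus G$.

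For large $N$, we may embed a simplicial model of $\Gamma$ in $M\times\R^N\subset Q=M\times S^N$, lifting the retraction up to homotopy. Let $\nu$ be a regular neighborhood. It is parallelizable, so by Hirsch's theorem it immerses in $\R^n$, where $n=\dim Q$. If $n>2\dim\Gamma$, general position makes the immersion injective on $\Gamma$, and we shrink $\nu$ to obtain an embedding.

The homotopy fiber of $\nu\to Q$ is $\tilde\Gamma\times\Omega S^N$, and $C_\bullet(\Omega S^N;\C)\simeq\C[y]$. Apply Proposition~\ref{prop:carve}. By hypothesis, $\Q\oplus G$ and $G$ generate the same thick subcategory.
\end{proof}

\section{A localization of the Weyl algebra}\label{s:alg}

Fix $m\geq2$ and put $d=m-1$. Throughout, $i\in\Z/3$ and $1\leq a\leq d$. The constants $c,C$ depend only on $m$.

\subsection{The construction}\label{ss:construction}
Define a polynomial one-parameter group of affine maps of $\C^d$ by
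\[
\Phi^s(b)_a=\sum_{l=0}^a\binom sl b_{a-l},\qquad b_0:=1 .
\]
Thus $\Phi(b)=(b_1+1,\,b_2+b_1,\dots,b_d+b_{d-1})$. Let
\[
Y=\{(u_1,u_2,u_3)\in\C^3: u_1+u_2+u_3=1\}\times\C^d_b,\qquad \beta_i=\Phi^{u_{i+1}}(b).
\]
For each $i$, the functions $(u_i,u_{i+1},\beta_i)$ form a polynomial coordinate system on $Y$. Let $\tau_i$ be the vector field $\partial/\partial u_{i+1}$ in this system. One may picture the hyperplanes $u_i=0$ as the faces of a triangular prism. The orbits of $\tau_i$ rule the $i$-th face, and the label $\beta$ changes by $\Phi$ on passing to the next face.

Let $A$ be the algebra of polynomial differential operators on $Y\times\C^{3d}$. It is a Weyl algebra in $4d+2$ pairs of variables. Denote the coordinates on $\C^{3d}$ by $x_{i,a}$ and the corresponding derivatives by $\partial_{i,a}$, and put $\theta_{i,a}=x_{i,a}\partial_{i,a}$. Filter $A$ by the weights
\[
|x_{i,a}|=|\partial_{i,a}|=a,\quad |u_i|=2,\quad |b_a|=2a,\quad |\partial_u|=2m-2,\quad|\partial_{b_a}|=2m-2a .
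\]
Then $\operatorname{gr}A$ is a commutative polynomial ring. All the coordinate changes on $Y$ that we use, and their inverses, preserve the weighted degree filtration on functions. So the filtration on $A$ has the same description in each coordinate system.

Consider the $3d+2$ commuting elements
\begin{equation}\label{eq:xi}
\xi_i=\big(\ \theta_{i,a}-\beta_{i,a},\quad x_{i+1,a},\quad \partial_{i-1,a},\quad u_i,\quad \tau_i\ \big).
\end{equation}
They commute with $P_i=\C[\beta_i]$. The symbols of $\xi_i$ and $\beta_i$ together form a regular sequence. Let $E_i$ be the Koszul complex of right multiplication by $\xi_i$ on $A$, where each Koszul generator is given the weight of its entry. Set
\[
P=\prod_iP_i,\qquad E=\bigoplus_iE_i,\qquad E^\vee=\hom_A(E,A),\qquad B=E^\vee\otimes_AE .
\]
Then $E$ is a complex of $A$-$P$-bimodules, and $B$ is a dg algebra containing $P$. Up to shift, its block $B_{ii'}=E_i^\vee\otimes_AE_{i'}$ is the Koszul complex on $A$ of left multiplication by $\xi_i$ and right multiplication by $\xi_{i'}$. Put $\ov B=B/P$. The modules $E$, $E^\vee$, $B$ and $\ov B$ are blockwise filtered free over the $P_i$ on each relevant side, as one sees on symbols. So their tensor products over $P$ are derived tensor products.

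\begin{definition}
Let $T$ be the tensor algebra over $A$ of the bimodule $E\otimes_PE^\vee[1]$. Its differential is the internal one plus the derivation induced by the evaluation $E\otimes_PE^\vee\to A$.
\end{definition}

Thus $T=\bigoplus_{k\geq0}T_k$, with $T_0=A$ and
\[
T_k=E\otimes_PB^{\otimes_P(k-1)}\otimes_PE^\vee[k].
\]
It is the bar construction of $E$, $B$, $E^\vee$ relative to $P$, augmented to $A$. Give $T_k$ the tensor filtration raised by $wk$. Here $w$ is a constant so large that $F^pT_k=0$ for $p<k$. This makes $T$ a filtered dg algebra.

\begin{lemma}\label{lem:loc}
The endomorphism algebra of $A$ in $\Perf A/\langle E\rangle$ is $T$. The same holds after tensoring $A$, $E$ and $T$ with a graded algebra. Moreover, $T\otimes^{\mathbb L}_AT\simeq T$.
\end{lemma}

\begin{proof}
The left module $T/A$ lies in the localizing subcategory generated by $E$. The complex $\hom_A(E,T)=E^\vee\otimes_AT$ is the augmented bar resolution of the $B$-module $E^\vee$, so it is acyclic. Hence $A\to T$ is the Bousfield localization of $A$ away from $E$. By \cite{neeman}, the endomorphism algebra in question is $\operatorname{RHom}_A(T,T)$. Right multiplication identifies this with $T$, since restriction to $\operatorname{RHom}_A(A,T)$ is a quasi-isomorphism. Tensoring with a graded algebra does not affect the argument. Finally, $T\otimes_AE$ is also an acyclic bar complex, so $T\otimes_A^{\mathbb L}(T/A)=0$.
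\end{proof}

\begin{lemma}\label{lem:cell}
The algebra $T$ is cellular.
\end{lemma}

\begin{proof}
The Weyl algebra has a standard finite cell model $\hat A\to A$. It is the cobar construction on the exterior coalgebra of the generators, with the commutator constants added to the differential on $\bigwedge^2$. Its associated graded is the Koszul resolution of $\operatorname{gr}A$. So $\hat A\to A$ is a surjective quasi-isomorphism on each $F^p$.

Suppose that $\hat R\to R$ has this property, and adjoin to $R$ a free generator $e$ of weight $q$ with $de\in F^qR$. The cycle $de$ lifts to a cycle in $F^q\hat R$. The resulting map $\hat R\langle e\rangle\to R\langle e\rangle$ again has the property, as one sees by filtering by the number of $e$'s.

Now replace the diagonal of each $P_i$ by its Koszul resolution. This gives a filtered quasi-isomorphism $\mathcal M\to E\otimes_PE^\vee$ from a bounded complex of finitely generated free $A$-bimodules. Both sides are filtered free as left and as right modules. So the induced map $T_A(\mathcal M[1])\to T$ is a filtered quasi-isomorphism. Its source is obtained from $A$ by adjoining finitely many free generators of positive weight.
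\end{proof}

\subsection{The blocks of $B$}
We work in the filtered derived category of $P$-bimodules. By the Rees construction $V\mapsto\bigoplus_pF^pV\cdot h^p$, we regard it as part of the derived category of graded modules over the Rees ring of $P\otimes P$. We will often use the following remark. If some of the operators in a Koszul complex have symbols which form a regular sequence, then dividing out by them is a filtered quasi-isomorphism onto the Koszul complex of the remaining operators.

\begin{lemma}\label{lem:diag}
For some $c$, multiplication by $h^c$ on $\ov B_{ii}$ is zero in the derived category.
\end{lemma}

\begin{proof}
In the coordinates $(u_i,u_{i+1},\beta_i)$, the algebra $A$ is a tensor product of smaller Weyl algebras, each containing one entry of $\xi_i$. Divide out by the right multiplications. Then $B_{ii}$ becomes a tensor product of two-term complexes.

An entry which is a coordinate or a derivative contributes $\pm d/ds:\C[s]\to\C[s]$. For an entry $\theta-\beta$, the quotient by the left ideal is $\C[\partial_\beta]\otimes\C\langle x,\partial\rangle$. If $[\theta,f]=\lambda f$, then left multiplication by $\theta-\beta$ acts on the quotient by
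\[
\partial_\beta^{\,l}\otimes f\longmapsto(\lambda\,\partial_\beta^{\,l}+l\,\partial_\beta^{\,l-1})\otimes f .
\]
Each of these operators has a right inverse which raises weight by a bounded amount, uniformly in $\lambda$. The kernels are $\C$ and $\C[\theta]=\C[\beta]$, respectively.

So $B_{ii}$ has finite depth, and $P_i\to H(B_{ii})$ is an isomorphism of filtered spaces. Hence $\ov B_{ii}$ is acyclic of finite depth, which says that a power of $h$ kills the cohomology of its Rees complex. On a complex concentrated in $r$ consecutive degrees, a composite of $r$ endomorphisms which vanish on cohomology is zero in the derived category.
\end{proof}

Put $J_+=\Z_{\geq0}^d$, $J_-=\Z_{<0}^d$ and $\|j\|=\sum_aa|j_a|$.

\begin{lemma}\label{lem:off}
In the filtered derived category of bimodules,
\[
B_{i,i\pm1}\cong\bigoplus_{j,j'\in J_\pm}V_{jj'},
\]
where $\beta_i$ acts on the left of $V_{jj'}$ by the scalars $j$, and $\beta_{i\pm1}$ acts on the right by the scalars $j'$. The $V_{jj'}$ have uniformly bounded depth. They are acyclic unless $j'=\Phi^{\pm1}(j)$. In that case the cohomology is one-dimensional, of weight $\|j\|+\|j'\|+O(1)$.
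\end{lemma}

\begin{proof}
By symmetry it suffices to treat $B_{12}$ and $B_{21}$. Use the coordinates $(u_1,u_2,s)$, where $s=\Phi^{u_2-u_1}(b)$. In these coordinates,
\[
\tau_1=\partial_{u_2},\qquad\tau_2=-\partial_{u_1},\qquad\beta_1=\Phi^{u_1}(s),\qquad\beta_2=\Phi^{1-2u_2}(s).
\]

For $B_{12}$, divide out by $x_2,\partial_3,u_1,\partial_{u_2}$ on the left, and by $x_3,\partial_1,u_2,\partial_{u_1}$ on the right. (We omit the index $a$.) Their symbols are distinct coordinates of $\operatorname{gr}A$. The quotient is
\[
\C[x_1]\otimes\C[\partial_2]\otimes A_s,\qquad A_s=\C\langle s,\partial_s\rangle .
\]
On it, $\beta_1$ acts on the left as $s$, and $\beta_2$ acts on the right as $\Phi(s)$. The operator $\theta_1$ acts on the left of $x_1^j$ by $j$, and $\theta_2$ acts on the right of $\partial_2^{j'}$ by $j'$. So the remaining Koszul complex splits as a sum over $j,j'\in J_+$.

The summand indexed by $(j,j')$ is the Koszul complex on $A_s$ of $j-s$ on the left and $j'-\Phi(s)$ on the right, shifted in weight by $\|j\|+\|j'\|+O(1)$. This is the derived tensor product of $A_s$ over $P_1\otimes P_2$ with a one-dimensional module. Resolving $A_s$ instead of that module, we obtain an isomorphic object $V_{jj'}$ with scalar actions.

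To compute its underlying filtered complex, divide out by the right multiplications. We get $\C[\partial_s]$, with the $d$ operators
\[
\lambda_a+\frac{\partial}{\partial(\partial_{s_a})},\qquad\lambda=j-\Phi^{-1}(j').
\]
This is a tensor product of $d$ two-term complexes. If $\lambda_a\neq0$, the $a$-th operator has an inverse which does not raise weight. If $\lambda_a=0$, it is onto with kernel $\C$, and integration raises weight by a fixed amount. This proves the lemma for $B_{12}$.

For $B_{21}$, the two sides are exchanged. The quotient is again $\C[x_1]\otimes\C[\partial_2]\otimes A_s$. But now $\theta_2$ acts on the left of $\partial_2^{\,l}$ by $-l-1$, and $\theta_1$ acts on the right of $x_1^{l'}$ by $-l'-1$. So the eigenvalues range over $J_-$. In the variable $s'=\Phi(s)$, the left action of $\beta_2$ is $s'$ and the right action of $\beta_1$ is $\Phi^{-1}(s')$. The rest is unchanged.
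\end{proof}

\subsection{The layers of the bar complex}
Let $\ov T$ be the normalized bar complex. Its layers $\ov T_k$ are obtained from the $T_k$ by replacing $B$ with $\ov B$. By the normalization theorem for simplicial objects, the projection $T\to\ov T$ has a chain section, which is an inverse up to a homotopy raising $k$ by one. Both are universal combinations of faces and degeneracies. So the section preserves the filtration and the homotopy raises it by at most $w$. Therefore
\begin{equation}\label{eq:norm}
\gamma_T=\gamma_{\ov T},\qquad r_T(p,q+w)\leq r_{\ov T}(p,q).
\end{equation}

Form a quiver with vertices $v=(i,j)\in\Z/3\times\Z^d$. It has an arrow $(i,j)\to(i\pm1,\Phi^{\pm1}j)$ whenever $j$ and $\Phi^{\pm1}j$ both lie in $J_\pm$. Since $J_+$ and $J_-$ are disjoint, each vertex has at most one outgoing arrow, and the sign is constant along a path. The first coordinate of $j$ then changes monotonically. So a path is determined by its endpoints.

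For $v=(i,j)$, let
\[
\delta_v=A/A(\xi_i,\beta_i-j),\qquad \delta_v^\vee=A/(\xi_i,\beta_i-j)A .
\]
These modules are nonzero, and they grow no faster than $A$.

\begin{proposition}\label{prop:layers}
For $k\geq2$, the complexes $\ov T_k$, with their internal differentials, have depth at most a constant $c$ independent of $k$. As filtered $A$-bimodules,
\[
H(\ov T_k)=\bigoplus_{\pi=(v_1\to\cdots\to v_k)}\delta_{v_1}\otimes W_\pi\otimes\delta^\vee_{v_k},\qquad\dim W_\pi=2^{d(k-2)} .
\]
If $v_l=(i_l,j^{(l)})$ and $\|\pi\|=\sum_l\|j^{(l)}\|$, then the weights of $W_\pi$ lie between $\|\pi\|-Ck$ and $2\|\pi\|+Ck$.
\end{proposition}

\begin{proof}
The complex $\ov T_k$ is a direct sum over words $(i_1,\dots,i_k)$. If two consecutive letters agree, the summand has a factor $\ov B_{ii}$. By Lemma~\ref{lem:diag}, $h^c$ is then zero on the summand, so it is acyclic of depth at most $c$.

For the other words, apply Lemma~\ref{lem:off} to each factor. Write $\C_j$ for the one-dimensional $P_i$-module at $j$. The actions on the $V_{jj'}$ are scalar, so the summand splits into tensor products \emph{over $\C$} with factors of three kinds.
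\begin{itemize}
\item At the two ends stand $E_{i_1}\otimes_{P_{i_1}}\C_j$ and $\C_{j'}\otimes_{P_{i_k}}E_{i_k}^\vee$. By regularity of the symbols, these are filtered resolutions of modules $\delta_v$ and $\delta^\vee_{v'}$, up to a fixed shift.
\item There are $k-1$ factors $V_{jj'}$.
\item Between these there are $k-2$ factors $\C_{j'}\otimes_{P_i}^{\mathbb L}\C_{j}$. Each is a Koszul complex on $d$ scalars and has depth at most $2d$. It is acyclic if $j\neq j'$. Otherwise it has dimension $2^d$ and zero differential.
\end{itemize}
Lemma~\ref{lem:filt}(c) bounds the depth. The products which are not acyclic are exactly those indexed by paths, and their weights are given by Lemma~\ref{lem:off}.
\end{proof}

\subsection{The two estimates}

\begin{proposition}\label{prop:upper}
The complex $T$ is $1/m$-small.
\end{proposition}

\begin{proof}
We first show that long paths are heavy. Along a path with $k$ vertices, the last coordinate $f(l)=j^{(l)}_d$ is a polynomial in $l$ of degree $d$, with leading coefficient $\pm1/d!$. Let $g=\lfloor k/m\rfloor$. The $d$-th difference of $f$ with step $g$ is $\pm g^d$, so $\sum_{r=0}^d|f(l+rg)|\geq(g/2)^d$. Summing over $l=1,\dots,g$ gives
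\begin{equation}\label{eq:heavy}
\|\pi\|\geq2^{-d}\lfloor k/m\rfloor^{m}.
\end{equation}

Now $F^p\ov T$ lies in the subcomplex $\ov T_{\leq p}$ formed by the layers with $k\leq p$. Put $q=p+c(p+1)$. Apply Lemma~\ref{lem:filt}(a) once for each layer, raising the filtration level by $c$ each time. This gives
\[
r_{\ov T}(p,q)\leq\dim F^q\ov T_{\leq1}+\sum_{k=2}^p\gamma_{\ov T_k}(q).
\]
The first term is polynomially bounded. By Proposition~\ref{prop:layers}, a path contributes to the sum only if $\|\pi\|\leq q+Ck=O(p)$. A path is determined by its first vertex and its length, so there are polynomially many such paths. By \eqref{eq:heavy}, each of them has $k=O(p^{1/m})$. Each contributes at most $2^{dk}$ times a fixed polynomial in $p$. We conclude by \eqref{eq:norm}.
\end{proof}

\begin{proposition}\label{prop:lower}
We have $\exp(p^{1/m})\preceq\gamma_T$.
\end{proposition}

\begin{proof}
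We must exclude cancellation between layers, and we do so using supports. For $v=(i,j)$, let $\Sigma_v\subset Y$ be the irreducible curve $\{u_i=0,\ \beta_i=j\}$. Distinct vertices give distinct curves. As an $\mathcal O(Y)$-module, $\delta_v$ is a direct sum of copies of $\C[u_{i+1},\partial_{u_i},\partial_{\beta_i}]$. Filtering by order in the derivatives gives graded pieces which are free over $\mathcal O(\Sigma_v)$. The same is true of $\delta_v^\vee$.

Hence every nonzero element of $\delta_v\otimes W_\pi\otimes\delta_{v'}^\vee$ has support exactly $\Sigma_v\times\Sigma_{v'}$ in $Y\times Y$. None of these surfaces contains another. Since a path is determined by its endpoints, there is no nonzero bimodule map $H(\ov T_k)\to H(\ov T_l)$ for $k>l\geq2$.

Let $G_k=\ov T_{\leq k}/\ov T_{\leq1}$. By induction on $k$, the bimodule $H(G_{k-1})$ is an iterated extension of the $H(\ov T_l)$ with $2\leq l<k$, and so the connecting map $H(\ov T_k)\to H(G_{k-1})$ vanishes. Thus $H(G_k)$ injects into $H(G_\infty)$. By Lemma~\ref{lem:filt}(b), $G_k$ has depth at most $ck$, and every class in $F^pH(\ov T_k)$ lifts to $F^{p+ck}H(G_k)$.

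Take the path with $k$ vertices which starts at $(1,0)$. Its labels are $j^{(l)}_a=\binom{l-1}a$, so $\|\pi\|=O(k^m)$. Therefore $\gamma_{G_\infty}(Ck^m)\geq2^{d(k-2)}$. The long exact sequence at level $p$ gives
\[
\gamma_{\ov T}(p)\geq\gamma_{G_\infty}(p)-\dim F^p\ov T_{\leq1},
\]
and the last term is polynomially bounded. We conclude by \eqref{eq:norm}.
\end{proof}

\section{Applications}

\subsection{A Calabi--Yau algebra of intermediate growth}

\begin{proof}[Proof of Theorem~\ref{thm:algebra}]
Take the finite cell model of $T$ from Lemma~\ref{lem:cell}. By Propositions~\ref{prop:upper} and~\ref{prop:lower}, its word growth is $\gamma_T\asymp\exp(p^{1/m})$. The Weyl algebra is Calabi--Yau: its bimodule dual $A^!$ is a shift of $A$. Since $T\otimes_A^{\mathbb L}T\simeq T$, we have $T^!\simeq T\otimes^{\mathbb L}_AA^!\otimes^{\mathbb L}_AT$, and this is the same shift of $T$.
\end{proof}

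\subsection{A Weinstein manifold of intermediate growth}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $M_1\to S^3\times S^3$ be the pullback of the unit tangent bundle of $S^6$ by a map of degree one. Then $M_1$ is closed, $2$-connected and stably parallelizable. Its minimal Sullivan model has generators $e,e'$ of degree $3$ and $e''$ of degree $5$, with $de''=2ee'$. This differential is quadratic, so $M_1$ is coformal. Thus $C_\bullet(\Omega M_1;\Q)$ is quasi-isomorphic to the enveloping algebra of its homotopy Lie algebra, with zero differential \cite{fht}. That Lie algebra is the Heisenberg algebra.

Set $M=M_1^{4d+2}\times S^3$. Then $C_\bullet(\Omega M;\Q)$ is quasi-isomorphic to the algebra $U$ with generators $p_r,q_r,z_r$ for $1\leq r\leq4d+2$, and one more generator $t$. Here $[p_r,q_r]=z_r$, and all other pairs of generators commute. The $z_r$ have homological degree $4$, and the other generators have degree $2$.

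Invert the central element $\zeta=t\prod_rz_r$. The elements $tp_r/z_r$ and $q_r/t$ have degree zero and satisfy the Weyl relations. Hence
\begin{equation}\label{eq:weyl}
U[\zeta^{-1}]\otimes\C[y]\cong A\otimes Z,\qquad Z=\C[t^{\pm1},z_1^{\pm1},\dots,z_{4d+2}^{\pm1}][y].
\end{equation}

The entries of \eqref{eq:xi} have rational coefficients. After multiplication by a power of $\zeta$, they become commuting homogeneous elements of $U$ of even degree. Let $G\in\Tw U$ be the direct sum of $\cone(\zeta)$ and the three resulting Koszul complexes. The trivial module $\Q$ is perfect over $U$, and it is a summand of $\cone(\zeta)\otimes_U\Q$. So it lies in the thick subcategory generated by $G$.

Let $X$ and $\Delta$ be given by Proposition~\ref{prop:realize}. By \eqref{eq:weyl}, killing $\cone(\zeta)$ produces $\Perf(A\otimes Z)$. In that category, the Koszul complexes become isomorphic to the $E_i\otimes Z$. Lemma~\ref{lem:loc} now gives
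\[
CW^\bullet(\Delta,\Delta)\simeq R:=T\otimes Z .
\]

Filter $Z$ by word length. It has zero differential and polynomial growth, so $R$ is $1/m$-small by Proposition~\ref{prop:upper}. Part (a) follows from Proposition~\ref{prop:compare}(a). The map $T\to R$ is injective on cohomology, and $T$ is cellular. So Propositions~\ref{prop:compare}(b) and~\ref{prop:lower} give $\exp(p^{1/m})\preceq\gamma_{\Delta,\Delta}$. Together with (a), this proves (b).
\end{proof}

\subsection{Non-affine manifolds without exponential growth}

\begin{corollary}
The manifolds $X$ of Theorem~\ref{thm:main} are not symplectomorphic to smooth affine varieties, and their boundaries are not contactomorphic to links of isolated complex singularities. Nevertheless, for every $K\in\W(X)$, every finitely generated subalgebra of $HW^\bullet(K,K)$ has subexponential growth.
\end{corollary}

\begin{proof}
In either of the two excluded cases, McLean \cite[Thm.\ 1.2]{mclean} bounds $\gamma_{\Delta,\Delta}$ by a polynomial. For the last statement, the filtration of Fact~\ref{fact:ck} is compatible with products. So the word growth of a finitely generated subalgebra is $\preceq\gamma_{K,K}\preceq\exp(p^{1/m})$.
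\end{proof}

\end{document}
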